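# Detecting nonexistence of solutions to monotone polynomial variational inequality problems in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper concerns variational inequality problems given by polynomials on convex sets that may be unbounded. The map is monotone and the constraints are concave, both on the feasible set only, and a strictly feasible point is given. We show that the distance to solvability can be computed to accuracy $\eta$ in time polynomial in the input size and $\log(1/\eta)$. As a consequence, the existence of a solution can be decided in time polynomial in the input size and $\log(1/\rho)$, where $\rho$ measures how far the constant term of the map must move to change the answer. No bound on solutions is assumed, and none of polynomial length holds: there are problems with $\rho=1$ whose solutions all have exponentially many digits. The same method solves convex polynomial programs with convex polynomial constraints.

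## 1 Introduction

Given polynomials $g_1,\dots,g_m$ and a polynomial map $F=(F_1,\dots,F_n)$, put
$$X:=\{x\in\mathbb R^n:\ g_i(x)\ge0\ (i=1,\dots,m)\}.$$
The *variational inequality problem* (VIP) asks for a point $x\in X$ with
$$(y-x)^TF(x)\ge0\quad\text{for all } y\in X. \tag{1.1}$$
We write $\mathrm{VI}(X,F)$ for this problem and $\mathrm{SOL}(X,F)$ for its set of solutions. The map is *monotone on $X$* if $(x-y)^T(F(x)-F(y))\ge0$ for all $x,y\in X$. Monotone VIPs include the optimality conditions of convex programs, convex-concave saddle point problems and many equilibrium models [9].

If $X$ is compact and convex, a solution exists, and for monotone $F$ the ellipsoid method solves the problem approximately in polynomial time; see [14] and [8, Theorem 2.7]. If $X$ is unbounded, the first task is to find out whether there is a solution at all. Nie, Sun, Tang and Zhang [16] point out that detecting nonexistence for unbounded or nonconvex $X$ is open. Their Moment-SOS method detects it under finiteness and archimedean hypotheses, but without a bound on the running time.

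For affine monotone maps on polyhedra, feasibility implies solvability and the problem is polynomial [12]. For nonlinear monotone maps this implication fails [15]. There are many sufficient conditions for existence [9, 10], and several iterative methods reveal nonexistence in the limit [2, 3, 18]. We know of no polynomial complexity bound for deciding existence in this setting.

The closest earlier work is by Slot, Steurer and Wiedmer [23]. They minimize a polynomial that is convex on all of $\mathbb R^n$ over a polyhedron in polynomial time, by proving that some minimizer has singly exponential norm. That route is closed for monotone VIPs. Khachiyan's constraints $x_1\ge2$, $x_{i+1}\ge x_i^2$ (see [17]) give a monotone quadratic VIP on a polyhedron whose solutions are all doubly exponential. No search in a ball of singly exponential radius can see them.

We decide existence without locating a solution. Let
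$$\mathcal R:=\{q\in\mathbb R^n:\ \mathrm{SOL}(X,F-q)\neq\emptyset\}.$$
The *distance to solvability* is $\delta:=\inf\{\|q\|_1:q\in\mathcal R\}$. The *margin* $\rho$ is the supremum of all $t\ge 0$ such that the problems $\mathrm{VI}(X,F-q)$ with $\|q\|_1<t$ are all solvable or all unsolvable. It resembles Renegar's distance to ill-posedness [19], but only the constant term is perturbed, so it can be far larger. Our contributions, under Assumption 2.1 below, are as follows.

- We compute $\delta$ to accuracy $\eta$ in time polynomial in the input size and $\log(1/\eta)$ (Theorem 3.2).
- We decide whether $\mathrm{VI}(X,F)$ has a solution in time polynomial in the input size and $\log(1/\rho)$, and return a certificate when it has none (Theorem 3.4). A version for KKT systems needs no strictly feasible point (Corollary 3.6).
- We show that the recession cone of $\operatorname{cl}\mathcal R$ is polyhedral. Whether $\mathrm{VI}(X,F-q)$ is solvable for every $q$ can be decided exactly in polynomial time (Theorem 3.2).
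- We extend the algorithmic result of [23] to nonlinear constraints, and to objectives that are convex only on the feasible set. The approximate minimizer is returned as a straight-line program (Theorem 4.5).

These results have limits. We do not decide the borderline case $\rho=0$. It contains the question whether a convex quartic takes a nonpositive value, whose complexity is listed as unknown in [23]. We also do not treat nonconvex sets or nonmonotone maps; for the latter, existence is NP-complete already in the affine case [7].

Section 2 collects preliminaries. Section 3 reduces the detection of nonexistence to a parametric concave maximization problem, which is solved in Section 4. Section 5 gives examples. Two auxiliary lemmas are proved in the appendix.

## 2 Preliminaries

**Notation.** We write $[m]:=\{1,\dots,m\}$, $e_j$ for the $j$th unit vector and $\|\cdot\|$ for the Euclidean norm. The Jacobian of $F$ is $DF$. The closure, interior and relative interior are denoted by cl, int and ri. A polynomial is given by its nonzero terms, with rational coefficients in binary and exponents in unary. The input size is $L$, and $d\ge2$ bounds all degrees, so we may assume $n,m,d\le L$. A rational object is *short* if its size is at most $L^c$. A number is *moderate* if it is at most $2^{L^c}$. Here $c$ is an absolute constant that may vary between statements. Running times refer to the Turing model.

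**Assumption 2.1.**

1. The set $X$ is convex, and every $g_i$ is concave on $X$.
2. The map $F$ is monotone on $X$.
3. The input contains a rational point $x_0$ with $g_i(x_0)>0$ for all $i$.

The algorithms do not test (1) and (2). By (3), $X$ contains a cube $Q:=x_0+[-r,r]^n$ with short $r>0$. Throughout, $a_i:=\nabla g_i(0)$.

### 2.1 Solvable perturbations

Let $N_X(x)$ be the normal cone and $K$ the recession cone of $X$. Then $\mathcal R$ is the range of $F+N_X$. This operator is maximal monotone [20, Theorem 3]. The range of a maximal monotone operator on $\mathbb R^n$ lies between a convex set and its closure [21, Theorem 12.41]. Hence
$$\operatorname{cl}\mathcal R\ \text{ is convex},\qquad \operatorname{int}\operatorname{cl}\mathcal R\subseteq\mathcal R. \tag{2.1}$$
Let $\sigma(v):=\sup_{q\in\mathcal R}v^Tq$ and $\operatorname{dom}\sigma:=\{v:\sigma(v)<\infty\}$. By convex duality, the $\ell_1$ distance from $q$ to $\mathcal R$ is
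$$\delta(q)=\max_{\|v\|_\infty\le1}\big(v^Tq-\sigma(v)\big), \tag{2.2}$$
and $\delta=\delta(0)$. Put $h_v(x):=v^TF(x)$.

**Lemma 2.2.** *If $v\in K$, then $\sigma(v)=\sup_{x\in X}h_v(x)$. Otherwise $\sigma(v)=+\infty$.*

*Proof.* If $v\in K$, then $v^T\nu\le0$ for every normal vector $\nu$, with equality for $\nu=0$. This gives the first claim. If $v\notin K$, then $z:=x_0+tv\notin X$ for some $t>0$. Let $x$ be the projection of $z$ onto $X$, and let $\nu:=z-x\in N_X(x)$. Then
$$0<\|\nu\|^2=\nu^T(x_0-x)+t\,\nu^Tv\le t\,\nu^Tv.$$
Since $F(x)+s\nu\in\mathcal R$ for all $s\ge0$, we get $\sigma(v)=+\infty$. ∎

We call $w$ a *certificate* if $\sigma(w)<0$. In that case, for every $x\in X$, the point $y=x+w$ lies in $X$ and violates (1.1).

### 2.2 Concave polynomials

For a polynomial $p$, let
$$W(p):=\{u:\ \nabla^2p(x)u=0\text{ for all }x\in\mathbb R^n\}.$$
This subspace is defined by linear equations that can be read from the coefficients of $p$. For $u\in W(p)$, the function $u^T\nabla p$ is constant, so
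$$p(x+u)=p(x)+\nabla p(0)^Tu\quad\text{for all }x\in\mathbb R^n. \tag{2.3}$$
If $p$ is concave on $X$, then $u\in W(p)$ exactly when $u^T\nabla^2p(x)u=0$ on $X$. This holds because the Hessian is semidefinite on $X$ and $X$ has interior points. Consequently,
$$W(p_1+p_2)=W(p_1)\cap W(p_2)\quad\text{if }p_1,p_2\text{ are concave on }X. \tag{2.4}$$

The next lemma is a local version of the structure theorem in [23], which builds on [1, Lemma 5]. It is proved in the appendix.

**Lemma 2.3.** *Let $p$ be a short polynomial that is concave on a convex set $Y\supseteq Q$. Suppose $\nabla p(0)\perp W(p)$, and let $P$ be the orthogonal projection onto $W(p)^\perp$. Then there is a moderate $C>0$ such that*
$$p(x)\le C-\|Px\|^2/C\quad\text{for all }x\in Y.$$

### 2.3 Polyhedra and convex minimization

The span and a short relative interior point of a short polyhedral cone can be found in polynomial time by linear programming. The following fact comes from the decomposition theorem for polyhedra and Cramer's rule [22, Chapters 8 and 10].

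**Lemma 2.4.** *For a short matrix $A$ there is a moderate $C$ with the following property. If $b$ is a real vector and $Au\ge b$, then $u=u'+u''$ with $Au'\ge b$, $\|u'\|\le C\|b\|$ and $Au''\ge0$.*

We use the ellipsoid method in the following form; see the appendix.

**Lemma 2.5.** *Let $N\ge1$. Let $Y\subseteq\mathbb R^k$ be a compact convex set that lies in the ball of radius $N$ and contains a ball of radius $1/N$ with a given rational center. Let $f$ be continuous and convex on $Y$, with $|f|\le N$. Suppose one oracle decides membership of rational points in $Y$, and another evaluates $f$ at rational points of $Y$ to any accuracy. Then a rational $y\in Y$ with $f(y)\le\min_Yf+\eta$ can be found in oracle time polynomial in $k$, $\log N$, $\log(1/\eta)$ and the size of the center.*

## 3 Detecting nonexistence of solutions

Assumption 2.1 is in force throughout this section.

### 3.1 Computing the distance to solvability

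For a general $v$, the polynomial $h_v$ is not concave, so Lemma 2.2 does not give a tractable formula for $\sigma$. The key observation is that $h_v$ is concave on a polyhedral cone of directions that contains $\operatorname{dom}\sigma$. Let $S:=DF+DF^T$ and
$$C_0:=\{v:\ S(x)v\equiv0,\ \ v\in W(g_i)\text{ and }a_i^Tv\ge0\ \ (i\in[m])\}.$$
This is a short polyhedral cone, computable from the coefficients.

**Proposition 3.1.** *We have $\operatorname{dom}\sigma\subseteq C_0\subseteq K$. For every $v\in C_0$, the polynomial $h_v$ is concave on $X$.*

*Proof.* The inclusion $C_0\subseteq K$ follows from (2.3). Let $\sigma(v)<\infty$, so that $v\in K$, and let $x\in X$.

The polynomial $t\mapsto g_i(x+tv)$ is concave and nonnegative on $[0,\infty)$. It is therefore affine with nonnegative slope. Thus $v\in W(g_i)$ and $a_i^Tv\ge0$.

The polynomial $t\mapsto h_v(x+tv)$ is nondecreasing on $[0,\infty)$ by monotonicity. It is also bounded above, so it is constant. Hence $v^TS(x)v=0$ on $X$. Monotonicity gives $S(x)\succeq0$ on $X$, so $S(x)v$ vanishes on $X$ and therefore identically. This shows $v\in C_0$.

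Now let $v\in C_0$. From $Sv=0$ we get
$$DF(x)v=-DF(x)^Tv=-\nabla h_v(x),\qquad v^T\nabla h_v(x)=0.$$
The second identity shows that $h_v$, and hence $\nabla^2h_v$, is constant along $v$. Differentiating the first shows that the derivative of $DF$ in the direction $v$ is $-\nabla^2h_v$. Therefore
$$S(x+tv)=S(x)-2t\,\nabla^2h_v(x).$$
For $x\in X$, the left side is positive semidefinite for all $t\ge0$. Letting $t\to\infty$ gives $\nabla^2h_v(x)\preceq0$. ∎

**Theorem 3.2.**

1. *The closure $D$ of $\operatorname{dom}\sigma$ is a polyhedral cone. It can be computed in polynomial time, as a projection of a short polyhedral cone. In particular, one can decide in polynomial time whether $\mathrm{VI}(X,F-q)$ is solvable for all $q$.*
2. *Given a rational $\eta\in(0,1)$, one can compute a rational vector $w$ and a rational number $\hat\delta$ with*
$$\|w\|_\infty\le1,\qquad\sigma(w)\le-\hat\delta,\qquad\delta-\eta\le\hat\delta\le\delta,$$
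*in time polynomial in $L$ and $\log(1/\eta)$.*

*Proof.* By Lemma 2.2 and Proposition 3.1, $\sigma$ has the form studied in Section 4, with $H=F$. Proposition 4.3 gives $D$. Theorem 4.4 and (2.2) give (2). By (2.1), $\mathcal R=\mathbb R^n$ holds if and only if $\operatorname{cl}\mathcal R=\mathbb R^n$, that is, $D=\{0\}$. This is checked by linear programming. ∎

The recession cone of $\operatorname{cl}\mathcal R$ is the polar of $D$, so it is polyhedral too.

### 3.2 Deciding solvability

**Algorithm 3.3.** For a VIP satisfying Assumption 2.1, do the following.

- **Step 0.** Set $\eta:=1$.
- **Step 1.** For each $q\in\{0,\pm\eta e_1,\dots,\pm\eta e_n\}$, apply Theorem 3.2(2) to $F-q$ with accuracy $\eta/2$. Denote the output by $w(q)$ and $\hat\delta(q)$.
- **Step 2.** If $\hat\delta(0)>0$, report that $\mathrm{SOL}(X,F)=\emptyset$, return the certificate $w(0)$ and stop.
- **Step 3.** If $\hat\delta(q)\le0$ for all $q=\pm\eta e_j$, report that $\mathrm{SOL}(X,F)\ne\emptyset$ and stop. Otherwise set $\eta:=\eta/2$ and return to Step 1.

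**Theorem 3.4.** *Every answer given by Algorithm 3.3 is correct. If $\rho>0$, the algorithm stops in time polynomial in $L$ and $\log(2+1/\rho)$.*

*Proof.* If it stops in Step 2, then $\sigma(w(0))<0$, so there is no solution.

Suppose it stops in Step 3. Then $\delta(\pm\eta e_j)\le\eta/2$ for all $j$. For any $v$ with $\|v\|_\infty=1$, one of the points $q=\pm\eta e_j$ has $v^Tq=\eta$. By (2.2), $\sigma(v)\ge\eta-\eta/2=\eta/2$. So $\operatorname{cl}\mathcal R$ contains the $\ell_1$ ball of radius $\eta/2$ about the origin, and (2.1) gives $0\in\mathcal R$.

Now suppose $\eta<\rho$. If the VIP is unsolvable, then $\delta\ge\rho$, so $\hat\delta(0)\ge\rho-\eta/2>0$ and the algorithm stops in Step 2. If it is solvable, then every $q$ in Step 1 lies in $\mathcal R$, so $\hat\delta(q)\le0$ and the algorithm stops in Step 3. Hence there are $O(\log(2+1/\rho))$ loops, and Theorem 3.2 bounds the cost of each. ∎

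**Remark 3.5.** Small margins are rare for every $X$ and $F$. Let $q$ be uniformly distributed in a unit cube. Then $\mathrm{VI}(X,F-q)$ has margin less than $t$ with probability at most $4nt$.

Indeed, every such $q$ lies in the dilation of $\operatorname{cl}\mathcal R$ by $[-t,t]^n$, but not in the erosion of $\operatorname{int}\operatorname{cl}\mathcal R$ by that cube. Dilation and erosion can be done one coordinate at a time. By convexity, each of these $2n$ steps changes the length of the section on a parallel line by at most $2t$.

A strictly feasible point is not needed if the constant terms of the constraints are perturbed as well. Let $\Omega$ be a rational polyhedron with nonempty interior, and consider the *KKT map*
$$\Phi(x,\lambda):=\Big(F(x)-\sum_{i=1}^m\lambda_i\nabla g_i(x),\ g_1(x),\dots,g_m(x)\Big)\quad\text{on }\Omega\times\mathbb R^m_+. \tag{3.1}$$
The solutions of $\mathrm{VI}(\Omega\times\mathbb R^m_+,\Phi)$ are the KKT pairs of $\mathrm{VI}(X\cap\Omega,F)$.

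**Corollary 3.6.** *In place of Assumption 2.1, suppose only that $F$ is monotone on $\Omega$ and every $g_i$ is concave on $\Omega$. Then Theorems 3.2 and 3.4 apply to $\mathrm{VI}(\Omega\times\mathbb R^m_+,\Phi)$.*

*Proof.* The matrix $D\Phi+D\Phi^T$ is block diagonal, with blocks $S-2\sum_i\lambda_i\nabla^2g_i$ and $0$. So $\Phi$ is monotone on $\Omega\times\mathbb R_+^m$. A short interior point of this polyhedron is found by linear programming. ∎

For $\Omega=\mathbb R^n$, this tests the emptiness of the KKT set used in [16].

## 4 Solving the concave subproblems

In this section $X$ satisfies parts (1) and (3) of Assumption 2.1. We are given a short polynomial map $H=(H_1,\dots,H_k)$ and a short cone
$$C_0=\{v\in\mathbb R^k:\ Ev=0,\ b_j^Tv\ge0\ (j\in[l])\}.$$
We assume that $h_v:=v^TH$ is concave on $X$ for every $v\in C_0$. Put $M:=DH(0)$, so that $\nabla h_v(0)=M^Tv$. Let
$$\sigma(v):=\sup_{x\in X}h_v(x)\quad(v\in C_0),\qquad\sigma(v):=+\infty\quad(v\notin C_0).$$
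This function is sublinear. Our goal is to minimize it over the unit cube.

The maximizers of $h_v$ may be doubly exponential. We first remove the constraints and directions responsible for this, and then show that the remaining problem has a singly exponential bound. Removing a constraint along a recession direction is a known device in existence proofs for convex polynomial programs [4, 5, 13], and our loop is a polyhedral form of facial reduction [6]. Here it is carried out for a whole cone of objectives at once.

### 4.1 Removing constraints and directions

For $I\subseteq[m]$ and $J\subseteq[l]$, let
$$X_I:=\{x:\ g_i(x)\ge0\ (i\in I)\},\qquad C_J:=\{v\in C_0:\ b_j^Tv=0\ (j\notin J)\}.$$

**Algorithm 4.1.**

- **Step 0.** Set $I:=[m]$ and $J:=[l]$.
- **Step 1.** Compute
$$W:=\bigcap_{i\in I}W(g_i)\ \cap\bigcap_{v\in C_J}W(h_v),$$
$$\Lambda:=\Big\{(v,\lambda)\in C_J\times\mathbb R_+^I:\ M^Tv+\sum_{i\in I}\lambda_ia_i\in W^\perp\Big\}.$$
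- **Step 2.** Find a short $(\bar v,\bar\lambda)\in\operatorname{ri}\Lambda$ with $\|\bar v\|_\infty\le1$. Put
$$I':=\{i\in I:\bar\lambda_i>0\},\qquad J':=\{j\in J:b_j^T\bar v>0\}.$$
- **Step 3.** If $(I',J')=(I,J)$, stop. Otherwise set $(I,J):=(I',J')$ and return to Step 1.

In the second intersection of Step 1, it suffices to let $v$ run through a basis of the span of $C_J$. There are at most $m+l+1$ loops. The data of each loop are determined by the input and by $(I,J)$, so their sizes do not accumulate. Hence the algorithm runs in polynomial time.

**Proposition 4.2.** *The following hold in every loop.*

1. *The set $X_I$ is convex, and the polynomials $g_i$ $(i\in I)$ and $h_v$ $(v\in C_J)$ are concave on it.*
2. *We have $\operatorname{dom}\sigma\subseteq C_J$, and $\sigma(v)=\sup_{X_I}h_v$ for all $v\in C_J$.*

*Proof.* Both statements hold at the start. Assume they hold for $(I,J)$. Put $\Gamma:=C_J\times\mathbb R_+^I$, and let $\Gamma':=C_{J'}\times\mathbb R_+^{I'}$, regarded as a face of $\Gamma$. The linear function
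$$\varphi(v,\lambda):=\sum_{j\in J\setminus J'}b_j^Tv+\sum_{i\in I\setminus I'}\lambda_i$$
is nonnegative on $\Gamma$, and its zero set in $\Gamma$ is $\Gamma'$. It vanishes at the relative interior point $(\bar v,\bar\lambda)$ of $\Lambda$, so it vanishes on $\Lambda$.

The cone $\Lambda$ is cut out of $\Gamma$ by the equations $\psi_u=0$ for $u\in W$, where
$$\psi_u(v,\lambda):=v^TMu+\sum_{i\in I}\lambda_ia_i^Tu.$$
By Farkas' lemma, there is $u\in W$ with $\psi_u\ge\varphi$ on $\Gamma$. Thus $\psi_u>0$ on $\Gamma\setminus\Gamma'$. On $\Gamma'$, the function $\psi_u$ is nonnegative and vanishes at $(\bar v,\bar\lambda)\in\operatorname{ri}\Gamma'$, so it vanishes on all of $\Gamma'$. This means
$$\begin{aligned}
a_i^Tu&=0\ \ (i\in I'), & a_i^Tu&>0\ \ (i\in I\setminus I'),\\
v^TMu&=0\ \ (v\in C_{J'}),\qquad & v^TMu&>0\ \ (v\in C_J\setminus C_{J'}).
\end{aligned}\tag{4.1}$$

By (2.3), $u$ is a recession direction of $X_I$. For $v\in C_J\setminus C_{J'}$, we have $h_v(x_0+tu)\to+\infty$ as $t\to\infty$. Hence $\operatorname{dom}\sigma\subseteq C_{J'}$.

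The polynomials $g_i$ $(i\in I')$ and $h_v$ $(v\in C_{J'})$ are constant along $u$. If $x\in X_{I'}$, then $x+tu\in X_I$ for all large $t$. Therefore $X_{I'}=X_I+\mathbb Ru$. This set is convex, and those polynomials are concave on it and have the same suprema on it as on $X_I$. ∎

### 4.2 Bounding the maximizers

From now on, $I,J,W,\Lambda,\bar v,\bar\lambda$ are the values in the last loop. So $\bar\lambda>0$ and $\bar v\in\operatorname{ri}C_J$. Let $D$ be the projection of $\Lambda$ onto the variable $v$.

**Proposition 4.3.** *The closure of $\operatorname{dom}\sigma$ is $D$. Moreover, there is a moderate $C\ge1$ with $\sigma(\bar v)\le C$ such that the following hold for all $v\in D$ with $\|v\|_\infty\le1$.*

1. *There is $\lambda$ with $(v,\lambda)\in\Lambda$ and $\|\lambda\|_\infty\le C$.*
2. *For all $0<\epsilon\le1$,*
$$\sigma(v+\epsilon\bar v)=\max\big\{h_{v+\epsilon\bar v}(x):\ x\in X_I,\ \|x\|_\infty\le(C/\epsilon)^d\big\}.$$

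*Proof.* Let $v\in\operatorname{dom}\sigma$. Every $u\in W$ with $a_i^Tu\ge0$ $(i\in I)$ is a recession direction of $X_I$. By (2.3) and Proposition 4.2, $v^TMu\le0$ for each such $u$. Farkas' lemma then gives $\lambda$ with $(v,\lambda)\in\Lambda$. Thus $\operatorname{dom}\sigma\subseteq D$. The inclusion $D\subseteq\operatorname{cl}\operatorname{dom}\sigma$ will follow from (2) by letting $\epsilon\to0$.

Part (1) is Lemma 2.4, applied to the linear system that defines $\lambda$ for the given $v$.

For (2), let $P$ be the orthogonal projection onto $W^\perp$, and let $C_1,C_2,\dots$ denote moderate constants. For $(v,\lambda)\in\Lambda$, put
$$\ell_{v,\lambda}:=h_v+\sum_{i\in I}\lambda_ig_i.$$
On $X_I$, this polynomial is concave and at least $h_v$. By the definition of $\Lambda$, its gradient lies in $W^\perp$ at every point. Take $\lambda$ as in (1). The tangent plane at $x_0$ then gives
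$$h_v(x)\le\ell_{v,\lambda}(x)\le C_1(1+\|Px\|)\qquad(x\in X_I). \tag{4.2}$$

Since $\bar v\in\operatorname{ri}C_J$, for each $v'\in C_J$ we have $\bar v-sv'\in C_J$ for small $s>0$. By (2.4), $W(h_{\bar v})\subseteq W(h_{v'})$. Together with $\bar\lambda>0$ and (2.4), this gives $W(\ell_{\bar v,\bar\lambda})=W$. Lemma 2.3 now yields
$$h_{\bar v}(x)\le\ell_{\bar v,\bar\lambda}(x)\le C_2-\|Px\|^2/C_2\qquad(x\in X_I). \tag{4.3}$$
In particular, $\sigma(\bar v)\le C_2$.

Let $w:=v+\epsilon\bar v$, and let $x\in X_I$ satisfy $h_w(x)\ge h_w(x_0)$. The number $|h_w(x_0)|$ is moderate. Adding (4.2) to $\epsilon$ times (4.3) therefore gives $\|Px\|\le C_3/\epsilon$.

Write $x=z+u$ with $z=Px$ and $u\in W$. By (2.3), the condition $x\in X_I$ is the linear system
$$a_i^Tu\ge-g_i(z)\quad(i\in I),\qquad u\in W.$$
Its right-hand sides are at most $C_4/\epsilon^d$ in absolute value. By Lemma 2.4, $u=u'+u''$, where $u'$ solves the same system, $\|u'\|\le C_5/\epsilon^d$, and $u''\in W$ satisfies $a_i^Tu''\ge0$ for all $i\in I$. Since $(w,\lambda+\epsilon\bar\lambda)\in\Lambda$,
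$$w^TMu''=-\sum_{i\in I}(\lambda_i+\epsilon\bar\lambda_i)\,a_i^Tu''\le0.$$
So $x':=z+u'$ lies in $X_I$ and satisfies $h_w(x')\ge h_w(x)$. For a large enough moderate $C$, we have $\|x'\|_\infty\le(C/\epsilon)^d$. Part (2) now follows from Proposition 4.2(2) and compactness. ∎

We take $C=2^{L^c}$ for a suitable absolute constant $c$, so that $C$ is known to the algorithm. We may also assume that $Q\subseteq[-C,C]^n$ and $\|H(x_0)\|_1\le C$. Put
$$\delta:=-\inf_{\|v\|_\infty\le1}\sigma(v).$$
Since $\sigma(0)=0$ and $\sigma(v)\ge h_v(x_0)$, we have $0\le\delta\le C$.

**Theorem 4.4.** *Given a rational $\eta\in(0,1)$, one can compute rational $w$ and $\hat\delta$ with $\|w\|_\infty\le1$, $\sigma(w)\le-\hat\delta$ and $\delta-\eta\le\hat\delta\le\delta$, in time polynomial in $L$ and $\log(1/\eta)$.*

*Proof.* Choose a power of two $\epsilon$ with $\eta/(8C)\le\epsilon\le\eta/(4C)$. On the polytope
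$$Z:=\{(v,\lambda)\in\Lambda:\ \|v\|_\infty\le1,\ \|\lambda\|_\infty\le C\},$$
consider the function $f(v,\lambda):=\sigma(v+\epsilon\bar v)$.

By Proposition 4.3(2), $f(v,\lambda)$ is the maximum of a concave polynomial over $X_I\cap[-R,R]^n$, where $R=(C/\epsilon)^d$. This set is convex and contains $Q$, and membership in it is decided by evaluating the $g_i$. The number $\log R$ is polynomial in $L$ and $\log(1/\eta)$. So Lemma 2.5 evaluates $f$ to any accuracy in polynomial time.

The same formula shows that $f$ is continuous and convex on $Z$, and that $\log(1+\max_Z|f|)$ is polynomially bounded. We apply Lemma 2.5 again, within the affine hull of $Z$. This gives a rational $(v,\lambda)\in Z$ and a rational $s$ with
$$f(v,\lambda)\le s\le\min_Zf+2\epsilon.$$
By Proposition 4.3, every $v'\in\operatorname{dom}\sigma$ with $\|v'\|_\infty\le1$ is the first component of a point of $Z$. Sublinearity gives $\sigma(v'+\epsilon\bar v)\le\sigma(v')+\epsilon C$. Hence $s\le-\delta+\epsilon(C+2)$.

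Put $w:=(v+\epsilon\bar v)/(1+\epsilon)$ and $\hat\delta:=-s/(1+\epsilon)$. Then $\|w\|_\infty\le1$ and $\sigma(w)\le-\hat\delta$, which also gives $\hat\delta\le\delta$. Finally,
$$\hat\delta\ge\delta-\epsilon\delta-\epsilon(C+2)\ge\delta-4C\epsilon\ge\delta-\eta.\qquad∎$$

### 4.3 Convex polynomial programs

A *straight-line program* is a list of additions and multiplications that starts from rational constants. It can describe numbers with exponentially many digits.

**Theorem 4.5.** *Let $X$ satisfy parts (1) and (3) of Assumption 2.1, and let $f$ be a rational polynomial that is convex on $X$. One can decide in polynomial time whether $f$ is bounded below on $X$. If it is, one can compute a straight-line program for a point $x\in X$ with $f(x)\le\inf_Xf+\eta$, together with the rational number $f(x)$, in time polynomial in $L$ and $\log(1/\eta)$.*

*Proof.* Run Algorithm 4.1 with $k=1$, $H=-f$ and $C_0=\mathbb R_+$. If the final cone $C_J$ is $\{0\}$, then $\sigma(1)=+\infty$ and $f$ is unbounded below. Otherwise $\bar v>0$. Proposition 4.3(2), with $v=0$ and $\epsilon=1$, then shows that $\inf_Xf$ is the minimum of $f$ over $X_I\cap[-C^d,C^d]^n$. Lemma 2.5 gives a rational $\eta$-minimizer $x$ in this set.

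Now go through the loops in reverse order. For the loop that passed from $(I,J)$ to $(I',J')$, find a short $u\in W$ satisfying (4.1) by linear programming, and replace $x\in X_{I'}$ by
$$x+\Big(\sum_{i\in I\setminus I'}\frac{1+g_i(x)^2}{a_i^Tu}\Big)u.$$
By (2.3) and (4.1), the new point lies in $X_I$ and has the same value of $f$. At the end, $x\in X$. Each replacement adds polynomially many operations to the program. ∎

If the $g_i$ are concave on $\mathbb R^n$, no starting point is needed to test feasibility approximately. Apply Theorem 4.5 to maximize $s$ subject to $s\le1$ and $g_i(x)\ge s$ for all $i$. The point $x=0$ with a sufficiently negative $s$ is strictly feasible.

## 5 Examples

The examples are computed by hand. Each uses the map (3.1) with $\Omega=\mathbb R^n$, and $\sigma,\mathcal R,\delta,\rho$ refer to that map.

**Example 5.1.** Let $n\ge2$, $F=e_n$, $g_1=x_1-2$ and $g_i=x_i-x_{i-1}^2$ for $2\le i\le n$. Every solution has $x_n\ge2^{2^{n-1}}$. The cone $C_0$ consists of the vectors $v=(se_n,\mu)$ with $s\in\mathbb R$ and $\mu\ge0$, and
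$$h_v(x,\lambda)=s(1-\lambda_n)+\sum_{i=1}^n\mu_ig_i(x).$$
Algorithm 4.1 forces $\mu_n,\mu_{n-1},\dots,\mu_1$ to vanish, one in each loop. It ends with $D=\{(se_n,0):s\ge0\}$, where $\sigma=s$. So $\operatorname{cl}\mathcal R$ is the half-space $q_n\le1$, and $\rho=1$. Algorithm 3.3 reports in polynomial time that a solution exists, although no solution can be written down in binary in polynomial time.

**Example 5.2.** Let $n=1$, $F=0$, $g_1=1-x^2$ and $g_2=x-2$. Then $C_0=D=\{(0,\mu_1,\mu_2):\mu\ge0\}$, and
$$\sigma(0,\mu_1,\mu_2)=\mu_1-2\mu_2+\frac{\mu_2^2}{4\mu_1}\qquad(\mu_1>0).$$
For $\mu_1=0<\mu_2$, the value is $+\infty$. So $\operatorname{dom}\sigma$ is not closed, which is why the shift $\epsilon\bar v$ is needed in Proposition 4.3. Here $\delta=1$, and $w=(0,\tfrac12,1)$ is a certificate with $\sigma(w)=-1$.

**Example 5.3.** Let $n=1$, $F=1$ and $g_1=-x^2$, so that $\Phi=(1+2\lambda x,\,-x^2)$. Then
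$$\mathcal R=\{q:q_2<0\}\cup\{(1,0)\}.$$
There is no solution, yet $\delta=\rho=0$ and no certificate exists. This is the phenomenon found by Megiddo [15]. It is the borderline case that Theorem 3.4 leaves undecided.

## Appendix A. Proofs of the auxiliary lemmas

*Proof of Lemma 2.3.* Put $B:=-\nabla^2p$. For $a\in Q$ and $x\in Y$, the polynomial
$$\phi(t):=p(a)+t\,\nabla p(a)^T(x-a)-p(a+t(x-a))$$
is convex on $[0,1]$, and $\phi(0)=\phi'(0)=0$. Hence $0\le\phi\le\phi(1)$ on $[0,1]$. Markov's inequality states that a polynomial $\psi$ of degree at most $d$ satisfies $\max_{[0,1]}|\psi'|\le2d^2\max_{[0,1]}|\psi|$. Applied twice, it gives $\phi''(0)\le4d^4\phi(1)$, that is,
$$p(x)\le p(a)+\nabla p(a)^T(x-a)-\frac{(x-a)^TB(a)(x-a)}{4d^4}.$$
Averaging over $a\in Q$ gives
$$p(x)\le\alpha+\beta^Tx-\frac{x^T\bar Bx}{4d^4},$$
where $\bar B$ is the average of $B$ over $Q$. The average of a monomial over $Q$ is short, so $\alpha$, $\beta$ and $\bar B$ are short. The vectors $\nabla p(a)$ and $B(a)a$ are orthogonal to $W(p)$, so $\beta^Tx=\beta^TPx$.

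Since $B\succeq0$ on $Q$, the matrix $\bar B$ is positive semidefinite with kernel $W(p)$. The positive eigenvalues of a short positive semidefinite matrix have moderate reciprocals. Thus
$$p(x)\le\alpha+\|\beta\|\,\|Px\|-\mu\|Px\|^2$$
for some $\mu>0$ with $1/\mu$ moderate. The claim follows from $\|\beta\|\,\|Px\|\le\|\beta\|^2/(2\mu)+\mu\|Px\|^2/2$. ∎

*Proof of Lemma 2.5.* Let $y_0$ be the given center. The convex body
$$\mathcal E:=\{(y,t):\ y\in Y,\ f(y)\le t\le N+2\}$$
contains the ball of radius $1/N$ about $z_0:=(y_0,N+1)$, and the two oracles give a weak membership oracle for it. For a convex body with known inner and outer balls and a weak membership oracle, weak linear optimization takes oracle polynomial time [11, Section 4.3]. We use this to minimize $t$ with tolerance $\theta/N$, where $0<\theta<1$.

The output $z$ lies within $\theta/N$ of $\mathcal E$, so $(1-\theta)z+\theta z_0\in\mathcal E$. For an exact minimizer $z^*$, the ball of radius $\theta/N$ about $(1-\theta)z^*+\theta z_0$ lies in $\mathcal E$. So the last coordinate of $z$ is at most $\min_Yf+O(\theta N)$, and the same holds for $(1-\theta)z+\theta z_0$. Take $\theta$ to be a small multiple of $\eta/N$, and return the first component of $(1-\theta)z+\theta z_0$. ∎
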